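\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\Dom{{\rm Dom}\,}
\def\End{{\rm End}}
\def\Lip{{\rm Lip}}
\def\Tr{{\rm Tr}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cJ{{\mathcal J}}
\def\cL{{\mathcal L}}
\def\eps{\varepsilon}

\title[Spectral characterization at Lipschitz regularity]{The spectral characterization of manifolds at Lipschitz regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
One commutator with $|D|$ is enough to reconstruct a smooth manifold from a commutative spectral triple. We assume only the order one condition and the Lipschitz forms of finiteness and of strong regularity. We prove that the spectrum of the Lipschitz algebra is then a closed manifold of class $C^{1,\alpha}$ for every $\alpha<1$, that the spectral distance is Riemannian, and that $D$ is a Dirac operator. Nothing is assumed about dimension, orientability or the topology of the spectrum. This answers a question of Connes and contains his reconstruction theorem.
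\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Connes' reconstruction theorem \cite{Co}, conjectured in \cite{Co96}, recovers a closed smooth manifold from a commutative spectral triple $(\cA,\cH,D)$. Its hypotheses are of infinite order: every endomorphism of the $\cA$-module $\bigcap_k\Dom D^k$ must have bounded iterated commutators of all orders with $|D|$. The spectral distance, by contrast, involves a single commutator. In \cite[\S 12.5]{Co} Connes leaves open what becomes of the theorem under Lipschitz regularity, and points out that his proof needs at least $C^{1+\epsilon}$.

One might expect to obtain all Lipschitz manifolds, hence by \cite{Su79} all topological manifolds of dimension other than four, or even singular spaces. We show that one obtains the smoothable manifolds and nothing else. The smooth structure is thus a consequence of first order data.

By a commutative spectral triple we mean a commutative unital $*$-algebra $\cA$ of bounded operators on $\cH$, and a self-adjoint operator $D$ with compact resolvent, such that each $a\in\cA$ preserves $\Dom D$ and $[D,a]$ is bounded. We use three conditions.

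\begin{enumerate}
\item {\bf Order one.} $[[D,a],b]=0$ for all $a,b\in\cA$.
\item {\bf Lipschitz finiteness.} $D$ has a core $\cE$ which is a finite projective Hermitian $\cA$-module, and $D\cE\subset\cA''\cE$. Precisely, $\cE\simeq e\cA^n$ with $e=e^*=e^2\in M_n(\cA)$, and $\langle\xi,\eta\rangle=\lambda(\sum\xi_i^*\eta_i)$ on $\cE$ for some linear form $\lambda$ on $\cA$.
\item {\bf Lipschitz regularity.} Every $T\in\End_\cA(\cE)$ preserves $\Dom D$, and $[|D|,T]$ is bounded.
\end{enumerate}

Here $\cA''\cE$ denotes a linear span. A core has to replace $\bigcap\Dom D^k$ in (2), since the latter is not a module over Lipschitz functions. Condition (3) is the strong regularity of \cite{Co}, stopped after the first commutator. We use it only through the following consequence, where $\|\cdot\|_D$ is the graph norm.

\begin{enumerate}
\item[(3$'$)] Every $T\in\End_\cA(\cE)$ preserves $\Dom D$, and for $\xi,\eta\in\Dom D$
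\[
|\langle D\xi,DT\eta\rangle-\langle DT^*\xi,D\eta\rangle|\le C_T\,(\|\xi\|_D\|\eta\|+\|\xi\|\,\|\eta\|_D).
\]
\end{enumerate}

Let $\cL$ be the algebra of those $a\in\cA''$ which preserve $\Dom D$ and have bounded commutator with $D$. Let $X$ be the spectrum of its norm closure, and put
\[
d(x,y)=\sup\{|a(x)-a(y)|\;:\;a=a^*\in\cL,\ \|[D,a]\|\le1\}.
\]
We allow the components of a manifold to have different dimensions. Our main result is the following.

\begin{thm}\label{main}
Let $(\cA,\cH,D)$ be a commutative spectral triple satisfying {\rm(1)}, {\rm(2)} and either {\rm(3)} or {\rm(3$'$)}.
\begin{itemize}
\item $X$ is a closed $C^1$ manifold with a continuous Riemannian metric $g$. For each $\alpha<1$ it has a compatible $C^{1,\alpha}$ atlas in which $g$ is of class $C^\alpha$.
\item One has $\cL=\Lip(X)$ and $\cA''=L^\infty(X)$, and $d$ is the geodesic distance of $g$.
\item There is a Lipschitz Hermitian bundle $S$ on $X$ with $\cH=L^2(X,S)$ and $\Dom D=H^1(X,S)$. The operator $D$ is differential of order one, and $[D,f]^2=-|df|_g^2$ for real $f\in\cL$.
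\item $C^1(X)$ consists of the $f\in\cL$ for which $[D,f]$ is a continuous section of $\End\,S$.
\end{itemize}
\end{thm}

By \cite{Wh36} a $C^1$ manifold has a compatible smooth structure, unique up to diffeomorphism. Hence:

\begin{cor}\label{smoothable}
A compact space is homeomorphic to a closed smooth manifold if and only if it is the space $X$ of a commutative spectral triple satisfying {\rm(1)}, {\rm(2)}, {\rm(3)}.
\end{cor}

As in \cite{Co}, we view the matrix coefficients of $a\mapsto[D,a]$ as vector fields $\delta_j$, and we move around $X$ by their flows. At Lipschitz regularity this plan meets three obstacles.
\begin{enumerate}
\item[a)] The $\delta_j$ take values in $\cA''$. They cannot be composed on $\cA$, so there is no Lie bracket to control the flows.
\item[b)] There is no Sobolev embedding. At the outset $X$ is not known to be metrizable, and the balls for $d$ might have measure zero.
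\item[c)] There is no inverse function theorem. The flows are only Lipschitz, and the hypotheses do not provide any nonconstant function with continuous gradient.
\end{enumerate}

The heart of the paper is the solution of a). In \S\ref{weitz} we extract a weak Weitzenb\"ock formula from (3$'$). In \S\ref{brack} we combine it with the self-adjointness of $D$ to obtain a dense space of functions with two derivatives in $L^2$. A rigidity property of Clifford modules, applied to the $2$-jets of these functions at almost every point, shows that $[\delta_i,\delta_j]$ is a combination of the $\delta_k$ with {\em bounded} coefficients. In \S\ref{flows} this yields flows which commute up to second order. Point b) follows in \S\ref{dist} from this near commutation and the compactness of the resolvent. For c), we build bi-Lipschitz charts in \S\ref{charts}, and in \S\ref{holder} we turn them into $C^{1,\alpha}$ charts by averaging along the flows at a geometric sequence of scales.

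The converse is best expressed with the flat coframes of Sullivan \cite{Su95}. A {\em Dirac structure} on a Lipschitz manifold is a Lipschitz Clifford module over local coframes $\theta^a$ with $\theta^a,d\theta^a\in L^\infty$; see Definition \ref{dirac}.

\begin{thm}\label{converse}
Let $D_0$ be a Dirac operator of a Dirac structure $S$ on a closed Lipschitz manifold $Y$. The following are equivalent:
\begin{enumerate}
\item[(i)] $D_0$ is essentially self-adjoint on the Lipschitz sections of $S$;
\item[(ii)] the coframes are continuous in a $C^1$ structure compatible with the Lipschitz structure of $Y$.
\end{enumerate}
When they hold, $(\Lip(Y),L^2(Y,S),\overline{D_0})$ satisfies {\rm(1)}, {\rm(2)}, {\rm(3$'$)}. Every triple satisfying these conditions is of this form once $\cA$ is enlarged to $\cL$.
\end{thm}

Taking for $\cE$ the smooth domain, we recover \cite[Theorem 1.1]{Co}. The dimension and orientability axioms, the Dixmier trace and the higher commutators are not needed to identify $\cA$.

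\begin{thm}\label{smooth}
Under the hypotheses of Theorem \ref{main}, suppose that $\cE=\bigcap_k\Dom D^k$. Then $\cA=C^\infty(X)$ for a smooth structure on $X$.
\end{thm}

The reconstruction results of \cite{RV,Co,Ca,LRV} all assume regularity of infinite order. Low regularity has been studied from another side, starting from a given manifold or homology manifold. Sullivan \cite{Su95,Su99} proposed to detect smoothability through flat coframes and Dirac operators, and found that branching is the obstruction. Heinonen and Sullivan \cite{HS} extended the analysis of branching to metrically regular homology manifolds, and Heinonen and Keith \cite{HK} excluded it by a Sobolev condition on the coframes. The recent preprint \cite{X} is devoted to Sullivan's conjecture for spin Dirac operators on Lipschitz manifolds. The equivalence of (i) and (ii) above is a statement of the same kind. We have not compared the two in detail and claim no priority for that equivalence. The contribution of this paper is Theorem \ref{main}, in which neither a manifold nor a coframe is given.

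Several of our tools have precedents. The derivations $\delta_j$ and the computation of symbols by oscillating functions come from \cite[\S\S 4--5]{Co}. Measurable cotangent spaces and second order calculus almost everywhere are developed in \cite{We,Gi}, and flows of derivations in \cite{AT}. Charts adapted to vector fields with controlled brackets, on a given manifold, are studied in \cite{SS,SY}. The iteration of \S\ref{holder} is in the spirit of Reifenberg's construction.

The results above are proved in \S\ref{recon}. In \S\ref{final} we show that (3) cannot be replaced by regularity of $\cA$ and $[D,\cA]$ alone, even to infinite order.

\section{Preliminaries}\label{prelim}

Since $\langle D\xi,D\eta\rangle=\langle|D|\xi,|D|\eta\rangle$, the difference in (3$'$) equals
\[
\langle|D|\xi,[|D|,T]\eta\rangle-\langle[|D|,T^*]\xi,|D|\eta\rangle .
\]
So (3) implies (3$'$). Until the end of the proof of Theorem \ref{main} we assume (1), (2), (3$'$). Unless stated otherwise, the constants $C$ and those implicit in $O(\cdot)$ depend only on these data. Inner products are antilinear in the first variable.

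The element $\Tr\,e\in\cA$ has spectrum in $\{0,\dots,n\}$, so its spectral projections belong to $\cA$. The one for the value $0$ annihilates $\cE$, hence vanishes. For a projection $q\in\cA$, condition (1) gives $[D,q]=2q[D,q]$, hence $[D,q]=0$. Splitting the triple into a finite direct sum, we may therefore assume that $\Tr\,e=N$ is a positive integer.

Let $\eta_1,\dots,\eta_n\in\cE$ be the columns of $e$. Then $\lambda(a)=N^{-1}\sum\langle\eta_i,a\eta_i\rangle$. This extends $\lambda$ to a normal positive form on $\cA''$, which is faithful because the $\eta_i$ generate $\cE$. We write $\cA''=L^\infty=L^\infty(\lambda)$ and denote $\lambda$ by $\int$. Then $\cH=e(L^2)^n$, and the commutant of $\cA$ is $eM_n(L^\infty)e$.

Put $m=n^2$. Choose a real basis $\gamma_1,\dots,\gamma_m$ of the skew-adjoint $n\times n$ matrices, orthonormal for $N^{-1}\Tr(\gamma^*\gamma')$. By (1),
\[
\sigma(a):=[D,a]=\sum_j\gamma_j\,\delta_j(a)
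\]
with $*$-derivations $\delta_j:\cA\to L^\infty$. We write $\nabla=(\delta_1,\dots,\delta_m)$, and $\delta_v=\sum v_j\delta_j$ for $v\in\R^m$. We also put
\[
\Gamma(f,u)=\sum_j\delta_jf\,\delta_ju=-N^{-1}\Tr(\sigma(f)\sigma(u)).
\]
Let $B\in M_n(L^\infty)$ have columns $D\eta_i$. For $f\in\cA^n$ one has
\begin{equation}\label{Dform}
D(ef)=\sum_i\sigma(f_i)\eta_i+Bf=\sum_j\gamma_j\delta_jf+Bf .
\end{equation}
The symmetry of $D$ gives $\int\sigma(a)_{kl}=\langle D\eta_k,a\eta_l\rangle-\langle\eta_k,aD\eta_l\rangle$. Hence $\int\delta_ja=-\int d_ja$ with real $d_j\in L^\infty$, and
\begin{equation}\label{parts}
\int(\delta_ju)f=\int u\,\delta_j^\dagger f,\qquad \delta_j^\dagger=-\delta_j-d_j .
\end{equation}
Thus $\nabla$ is closable in $L^2$. Let $W$ be the domain of its closure, with the graph norm. The maps $\sigma$, $\Gamma$ and the identity \eqref{parts} extend to $W$.

If $u\in W^k$ is real and $F\in C^1(\R^k)$ has bounded derivative, then $F(u)\in W$ and the chain rule holds. For $u\in\cA^k$ this follows by polynomial approximation, and in general by taking limits. We use three standard consequences. The space $W$ is stable under multiplication by bounded elements of $W$ with bounded gradient. One has $\nabla u=0$ a.e.\ on $\{u=0\}$. A polynomial identity $P(u)=0$ can be differentiated a.e., by applying the chain rule to $\chi P$ with $\chi\in C_c^\infty(\R^k)$.

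\begin{lem}\label{dom}
\begin{enumerate}
\item[(a)] $\Dom D=eW^n$, formula \eqref{Dform} holds for $f\in W^n$, and the inclusion $W\subset L^2$ is compact.
\item[(b)] Let $u\in L^2$. If the forms $f\mapsto\int u\,\delta_j^\dagger f$ on $\cA$ are bounded for the $L^2$ norm, then $u\in W$.
\item[(c)] $\cL=\{u\in W\cap L^\infty:\nabla u\in L^\infty\}$, and $[D,u]=\sigma(u)$ on $\cL$.
\end{enumerate}
\end{lem}

\proof (a) As $D$ is closed, \eqref{Dform} extends to $W^n$, and $eW^n\subset\Dom D$. The endomorphism $T_{lk}:\xi\mapsto\xi_k\eta_l$ preserves $\Dom D$, so it is bounded there by the closed graph theorem. For $\xi\in\cE$ one has $DT_{lk}\xi=\sigma(\xi_k)\eta_l+\xi_kD\eta_l$. Hence $\|\nabla\xi_k\|_2\le C\|\xi\|_D$. Since $\cE$ is a core, $\Dom D\subset eW^n$. Compactness follows by embedding $W$ in $(\Dom D)^n$ through $u\mapsto(u\eta_l)_l$.

(b) For $\xi\in\cE$ one has $e_{kl}\delta_j\bar\xi_i=-\delta_j^\dagger(e_{kl}\bar\xi_i)+O(|\xi_i|)$. By \eqref{Dform}, the form $\xi\mapsto\langle D\xi,u\eta_l\rangle$ is therefore bounded. Since $D$ is self-adjoint with core $\cE$, we get $u\eta_l\in\Dom D$. Then $u=N^{-1}\sum ue_{ll}\in W$ by (a).

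(c) If $u\in L^\infty$ preserves $\Dom D$, then $u\eta_l\in\Dom D$ and so $u\in W$. By \eqref{Dform}, $[D,u]=\sigma(u)$ on $\cE$, and this is bounded exactly when $\nabla u$ is. The reverse inclusion follows from (a).
\endproof

For $u\in\cL$ we put $L(u)=\|\,|\nabla u|\,\|_\infty$.

\section{A weak Weitzenb\"ock formula}\label{weitz}

\begin{prop}\label{W}
For $f,u\in W$ one has
\begin{equation}\label{cliff}
\sigma(f)\sigma(u)+\sigma(u)\sigma(f)=-2\Gamma(f,u)\,e .
\end{equation}
There is a linear map $z:W\to M_n(L^2)$, with $|z(u)|\le C|\nabla u|$ a.e., such that
\begin{equation}\label{weitzen}
\int\sigma(f)\sigma(u)=-\int\Gamma(f,u)\,e+\int f\,z(u).
\end{equation}
\end{prop}

\proof Put $\beta(f,u)=\sigma(f)\sigma(u)+\Gamma(f,u)e$. Write $\equiv$ for equality modulo $O(\|f\|_W\|u\|_2+\|f\|_2\|u\|_W)$. Apply (3$'$) to $T=T_{lk}$, $\xi=\bar f\eta_i$ and $\eta=u\eta_k$. Here $T\eta=ue_{kk}\eta_l$ and $T^*\xi=\bar fe_{li}\eta_k$, so \eqref{Dform} gives
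\[
\int e_{kk}\,(\sigma(f)\sigma(u))_{il}\equiv\int e_{il}\,(\sigma(f)\sigma(u))_{kk}.
\]
Summing over $k$ yields $\int\beta(f,u)\equiv0$.

Let $a\in\cA$ be real and $\phi,\psi\in\cL$. Take $f=\phi\exp(-ita)$ and $u=\psi\exp(ita)$. Then
\[
\beta(f,u)=t^2\phi\psi\,\beta(a,a)+it\,(\psi\beta(\phi,a)-\phi\beta(a,\psi))+\beta(\phi,\psi),
\]
while the error term grows linearly as $t\to\infty$. The coefficient of $t^2$ shows that $\beta(a,a)=0$. By polarization and density $\beta$ is antisymmetric on $W$, which is \eqref{cliff}. The coefficient of $t$ now gives
\begin{equation}\label{osc}
\Big|\int\beta(\phi\psi,a)\Big|\le C(\|\phi\nabla a\|_2\|\psi\|_2+\|\phi\|_2\|\psi\nabla a\|_2).
\end{equation}
Given $f\in\cL$, take $\phi=(|f|^2+\eps)^{1/4}$ and $\psi=f/\phi$, and let $\eps\to0$. This gives $|\int\beta(f,a)|\le CL(a)\|f\|_1$. So $\int\beta(f,a)=\int fz(a)$ for a unique $z(a)\in M_n(L^\infty)$.

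With $\int\phi\psi z(a)$ on its left side, \eqref{osc} extends to all $\phi,\psi\in L^2$. Take for $\phi$ the indicator function of a measurable set $Y$, and for $\psi$ the same function times a phase. We get
\[
\int_Y|z(a)|\le C\lambda(Y)^{1/2}\|1_Y\nabla a\|_2 .
\]
Applying this to $Y=\{|z(a)|>s>C|\nabla a|\}$ for rational $s$ shows that $|z(a)|\le C|\nabla a|$ a.e. The map $z$ and \eqref{weitzen} extend to $W$ by linearity and continuity.
\endproof

In particular $\|[D,u]\|=L(u)$ for real $u\in\cL$.

\section{Second derivatives and Lie brackets}\label{brack}

Let $\Delta\ge0$ be the self-adjoint operator of the form $\int|\nabla u|^2$ on $W$. Its domain is dense in $W$.

\begin{lem}\label{H2}
Let $u\in\Dom\Delta$. Then $\delta_ju\in W$ for all $j$, and almost everywhere
\begin{equation}\label{Dw}
\sum_j\gamma_j\,\delta_j(\sigma(u))=(\Delta u)\,e+O(|\nabla u|).
\end{equation}
\end{lem}

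\proof Let $f\in\cA^n$. By \eqref{weitzen},
\begin{align*}
\langle\sigma(f_i)\eta_i,\sigma(u)\eta_l\rangle&=\int\Gamma(\bar f_i,u)e_{il}-\int\bar f_i\,z(u)_{il}\\
&=\int\bar f_i\,\big(e_{il}\Delta u-\Gamma(e_{il},u)-z(u)_{il}\big).
\end{align*}
By \eqref{Dform} we get $\langle D(ef),\sigma(u)\eta_l\rangle=\langle f,(\Delta u)\eta_l+R_l\rangle$, where $R_l$ does not depend on $f$ and $|R_l|\le C|\nabla u|$. By self-adjointness, the column $\sigma(u)\eta_l$ of $\sigma(u)$ lies in $\Dom D$, and its image under $D$ is $(\Delta u)\eta_l+R_l$. Lemma \ref{dom}(a) gives both assertions.
\endproof

We now differentiate the Clifford relation and compare the result with \eqref{Dw}. This is a problem of linear algebra. Braces denote anticommutators.

\begin{lem}\label{jets}
Let $c_1,\dots,c_k\in M_N(\C)$ be anticommuting skew-adjoint matrices with $c_a^2=-1$, and put $c(q)=\sum q_ac_a$. Let $\cJ$ be a real subspace of $\R^k\oplus M_N(\C)^k$ which projects onto $\R^k$. Suppose that for all $(q,J),(q',J')\in\cJ$ and all $a$,
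\begin{equation}\label{jethyp}
\{J_a,c(q')\}+\{c(q),J'_a\}\in\R1,\qquad {\rm dist}\Big(\sum_ac_aJ_a,\C1\Big)\le K|q| .
\end{equation}
Then for each $(q,J)\in\cJ$ there is a real {\em symmetric} matrix $h$ with
\[
\Big|J_a-\sum_bh_{ab}c_b\Big|\le C(k,N)\,K|q| .
\]
\end{lem}

\proof The maps $\kappa_b(Y)=c_bYc_b^{-1}$ are commuting involutions of $M_N(\C)$. Say that $Y$ has {\em type} $I\subset\{1,\dots,k\}$ if it commutes with $c_b$ for $b\in I$ and anticommutes with the other $c_b$. Every matrix is uniquely a sum $\sum_IY_I$ of matrices of the various types. The matrix $c_b$ has type $\{b\}$.

{\em Step 1.} Suppose that matrices $Z_{ab}$ satisfy
\begin{equation}\label{der}
\{Z_{ab},c_l\}+\{c_b,Z_{al}\}=0
\end{equation}
and that each $\sum_ac_aZ_{ab}$ is a scalar $s_b$. We claim that $Z=0$.

By \eqref{der}, $c_b\mapsto Z_{ab}$ defines a derivation of the Clifford algebra with values in $M_N(\C)$. This algebra is semisimple, so the derivation is inner:
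\[
Z_{ab}=[\omega_a,c_b]=(\omega_a-\kappa_b\omega_a)c_b .
\]
Put $\Omega=\sum c_a\omega_a$. Since $\sum_ac_a\kappa_b\omega_a=-\kappa_b\Omega+2\kappa_b(c_b\omega_b)$, the hypothesis reads $\Omega+\kappa_b\Omega-2\kappa_b(c_b\omega_b)=-s_bc_b$. Applying $\kappa_b$ gives
\begin{equation}\label{omega}
c_b\omega_b=\tfrac12(1+\kappa_b)\Omega+\tfrac12s_bc_b .
\end{equation}
Summing over $b$ shows that $\Omega_I=|I|\,\Omega_I$, hence $\Omega_I=0$, whenever $|I|\ne1$. By \eqref{omega}, $c_b\omega_b$ then has type $\{b\}$. So $\omega_b$ commutes with every $c_l$, and $Z=0$.

It follows that every solution of \eqref{der} satisfies
\[
|Z|\le C\max_b{\rm dist}\Big(\sum_ac_aZ_{ab},\C1\Big).
\]
The constant depends only on $k$ and $N$, because there are finitely many families $(c_a)$ up to unitary equivalence.

{\em Step 2.} Choose elements $(\epsilon_b,J^b)\in\cJ$ above the standard basis of $\R^k$. Write $\{J^b_a,c_l\}+\{c_b,J^l_a\}=-2s_{abl}$, so that $s_{abl}=s_{alb}$. The Christoffel symbols
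\[
h^b_{al}=\tfrac12(s_{abl}+s_{lab}-s_{bal})
\]
are symmetric in $a,l$ and satisfy $h^b_{al}+h^l_{ab}=s_{abl}$. Thus $Z_{ab}=J^b_a-\sum_lh^b_{al}c_l$ satisfies \eqref{der}. As $h^b$ is symmetric, $\sum_ac_aZ_{ab}$ differs from $\sum_ac_aJ_a^b$ by a scalar. Step 1 gives $|Z|\le CK$. This proves the lemma for linear combinations of the $(\epsilon_b,J^b)$.

{\em Step 3.} It remains to treat an element $(0,J)\in\cJ$. By \eqref{jethyp}, $\{J_a,c_b\}=-2h_{ab}$ with $h_{ab}\in\R$. So $Y_a=J_a-\sum_bh_{ab}c_b$ anticommutes with every $c_b$. Also by \eqref{jethyp},
\[
\sum_ac_aY_a+\sum_{a<b}(h_{ab}-h_{ba})c_ac_b\in\C1 .
\]
The terms on the left have as types the complements of the sets $\{a\}$ and $\{a,b\}$. These differ from each other and from the type of $1$. Hence $Y_a=0$ and $h$ is symmetric.
\endproof

\begin{thm}\label{bracket}
For $u\in\Dom\Delta$ one has $|\delta_i\delta_ju-\delta_j\delta_iu|\le C|\nabla u|$ a.e. There are bounded measurable functions $b_{ij}$ with values in $\R^m$ such that, for all $u,f\in W$,
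\begin{equation}\label{weakbr}
\int\delta_ju\,\delta_i^\dagger f-\int\delta_iu\,\delta_j^\dagger f=\int f\,\langle b_{ij},\nabla u\rangle .
\end{equation}
\end{thm}

\proof Let $\cD$ be a countable $\Q$-subspace of real elements of $\Dom\Delta$ which is dense in the real part of $W$. It can be chosen to contain any given real element of $\Dom\Delta$. We realize $L^\infty$ on a measure space and work at a point $x$ outside a null set, so that the countably many relations used below hold at $x$.

Let $P_x\subset\R^m$ be the span of the $\nabla u(x)$, $u\in\cD$. By density, $\nabla f(x)\in P_x$ a.e.\ for every real $f\in W$. Let $p_1,\dots,p_k$ be an orthonormal basis of $P_x$, and put $c_a=\sum_j(p_a)_j\gamma_j$. By \eqref{cliff} these are Clifford generators on $e(x)\C^n\simeq\C^N$. To $u\in\cD$ we attach the jet
\[
q_a=\langle p_a,\nabla u(x)\rangle,\qquad J_a=\sum_j(p_a)_j\,\big(e\,\delta_j(\sigma(u))\,e\big)(x).
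\]
Then $\sigma(u)(x)=c(q)$. The entries of $\sigma(u)=e\sigma(u)e$ belong to $W$, and $\nabla e$ is bounded. Therefore
\begin{equation}\label{dw}
\delta_i(\sigma(u))(x)=\sum_a(p_a)_iJ_a+O(|q|).
\end{equation}
Differentiating \eqref{cliff} and compressing by $e$ gives the first condition in \eqref{jethyp}. The second follows from \eqref{Dw} and \eqref{dw}, with $K$ independent of $x$ and $\cD$. The jets form a $\Q$-subspace, which is dense in its real span $\cJ$. So both conditions hold on $\cJ$.

Insert the conclusion of Lemma \ref{jets} in \eqref{dw}, and take the component along $\gamma_j$:
\[
\delta_i\delta_ju(x)=\sum_{a,b}(p_a)_i\,h_{ab}\,(p_b)_j+O(|\nabla u(x)|).
\]
The sum is symmetric in $i,j$, which proves the first assertion.

Consequently $\nabla u(x)\mapsto[\delta_i,\delta_j]u(x)$ extends to a linear form of norm at most $C$ on $P_x$. It is represented by a vector $b_{ij}(x)\in P_x$. The Gram--Schmidt process along an enumeration of $\cD$ shows that $b_{ij}$ is measurable. Now \eqref{weakbr} holds for $u\in\cD$ by \eqref{parts}, and for $u\in W$ by density.
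\endproof

\section{Exponentiation of the derivations}\label{flows}

In \S\S\ref{flows}--\ref{holder} all functions are real.

\begin{prop}\label{expo}
For $v\in\R^m$, the closure of $\delta_v:W\to L^2$ generates a strongly continuous group $t\mapsto U_{tv}$ on $L^2$. Each $U_v$ restricts to an automorphism of $L^\infty$ and preserves $W$. For $f\ge0$ and $u\in W$,
\begin{gather}
e^{-C|v|}\int f\le\int U_vf\le e^{C|v|}\int f,\label{quasi}\\
|\nabla U_vu-U_v\nabla u|\le(e^{C|v|}-1)\,U_v|\nabla u|\quad\text{a.e.}\label{grad}
\end{gather}
\end{prop}

\proof We may take $|v|=1$, and we write $U_t$ for $U_{tv}$. By \eqref{parts}, $\langle\delta_vu,u\rangle=O(\|u\|_2^2)$ on $W$. Let $f\in W$, let $\eps>0$ and let $\mu$ be large. The Lax--Milgram lemma gives $u\in\Dom\Delta$ with
\[
\mu u-\delta_vu+\eps\Delta u=f,\qquad\|u\|_2\le(\mu-C)^{-1}\|f\|_2 .
\]
By Lemma \ref{H2} and Theorem \ref{bracket},
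\[
\langle\delta_vu,\Delta u\rangle=\sum_j\langle\delta_j\delta_vu,\delta_ju\rangle=\sum_j\langle\delta_v\delta_ju,\delta_ju\rangle+O(\|\nabla u\|_2^2)=O(\|\nabla u\|^2_2).
\]
Pairing the equation with $\Delta u$ thus gives $\|\nabla u\|_2\le(\mu-C)^{-1}\|\nabla f\|_2$. A weak limit as $\eps\to0$ is a solution $u\in W$ of $(\mu-\delta_v)u=f$ with the same two bounds. The same holds for $-v$. By the Lumer--Phillips theorem the closure of $\delta_v$ generates a group with $\|U_t\|\le e^{C|t|}$. The formula $U_t=\lim_k(1-t\delta_v/k)^{-k}$ and weak compactness show that $U_t$ preserves $W$, with norm at most $e^{C|t|}$ there.

Let $u\in W$, and let $F\in C^1(\R)$ have bounded derivative. By the chain rule, $t\mapsto U_{-t}F(U_tu)$ has derivative zero in $L^2$. So $U_tF(u)=F(U_tu)$, and this extends to all $u\in L^2$ and all Lipschitz $F$. Taking for $F$ a truncation, and then a truncated square, we see that $U_t$ is an automorphism of $L^\infty$. The bound on $\|U_{\pm t}\|$, applied to square roots, gives \eqref{quasi}.

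For \eqref{grad}, put $w(t)=\nabla U_tu$, a weakly continuous function of $t$. Let $b$ be the matrix with rows $\sum_iv_ib_{ij}$. The element $y=\int_0^tU_su\,ds$ of $W$ satisfies $\delta_vy=U_tu-u\in W$. Applying \eqref{weakbr} to $y$ gives
\[
\int f\,(w(t)-w(0))=\int_0^t\Big(\int w(s)\,\delta_v^\dagger f-\int f\,bw(s)\Big)ds,\qquad f\in W .
\]
The operator $\delta_v^\dagger$ is a bounded perturbation of $-\delta_v$, so its closure is a generator. This closure is contained in the generator of $U_t^*$, hence equal to it. The identity therefore holds for all $f$ in the domain of that generator. Differentiating $s\mapsto\int w(s)\,U_{-s}^*f$, we find that $\tilde w(t)=U_{-t}w(t)$ satisfies
\[
\tilde w(t)=w(0)-\int_0^t(U_{-s}b)\,\tilde w(s)\,ds .
\]
Since $\|U_{-s}b\|_\infty\le C$, iteration gives $|\tilde w(t)-w(0)|\le(e^{C|t|}-1)|w(0)|$ a.e. Applying $U_t$ gives \eqref{grad}.
\endproof

\begin{lem}\label{lip}
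Each $U_v$ preserves $\cL$. For $u\in\cL$ and $|v|,|h|\le1$,
\begin{gather*}
\|U_vu-u\|_\infty\le|v|L(u),\qquad L(U_vu)\le e^{C|v|}L(u),\\
\|U_vU_hu-U_{v+h}u\|_\infty\le C|v||h|L(u).
\end{gather*}
Conversely, if $u\in L^\infty$ and $\|U_vu-u\|_\infty\le K|v|$ for all small $v$, then $u\in\cL$ and $L(u)\le K$.
\end{lem}

\proof The first estimate follows from $U_vu-u=\int_0^1U_{tv}\delta_vu\,dt$, and the second from \eqref{grad}. For the third, put $u_s=U_{sh}u$. Then
\[
\frac{d}{ds}\,U_{(1-s)(v+h)}U_{sv}u_s=U_{(1-s)(v+h)}\big(U_{sv}\delta_hu_s-\delta_hU_{sv}u_s\big),
\]
and by \eqref{grad} the right side is $O(|v||h|L(u))$ in $L^\infty$.

For the converse, let $u_v$ be a weak limit point of $(U_{tv}u-u)/t$ as $t\to0$. Then $|u_v|\le K|v|$, and $\int u\,\delta_v^\dagger f=\int u_vf$ for $f\in W$. By Lemma \ref{dom}(b), $u\in W$ and $\delta_vu=u_v$. Letting $v$ run over $\Q^m$ gives $|\nabla u|\le K$.
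\endproof

\section{The spectral distance}\label{dist}

We now regard $\lambda$ as a Radon measure on $X$. It has full support, and $\cA''=L^\infty(X,\lambda)$. There are homeomorphisms $\varphi_v$ of $X$ with $U_vf=f\circ\varphi_v$. For $|v|,|h|\le1$, Lemma \ref{lip} gives
\begin{equation}\label{P}
\begin{gathered}
d(\varphi_vx,x)\le|v|,\qquad d(\varphi_vx,\varphi_vy)\le e^{C|v|}d(x,y),\\
d(\varphi_h\varphi_vx,\varphi_{v+h}x)\le C|v||h| .
\end{gathered}
\end{equation}
Call $\varphi_{v_k}\cdots\varphi_{v_1}$ a {\em chain} of length $\ell=\sum|v_i|$. By induction on $k$, for $\ell\le1$,
\begin{equation}\label{chain}
d(\varphi_{v_k}\cdots\varphi_{v_1}x,\ \varphi_{v_1+\dots+v_k}x)\le C\ell^2 .
\end{equation}
Fix $r_0\le1/4$ with $Cr_0\le1/4$ for the constants above. Then $d(\varphi_vx,\varphi_{v'}x)\le2|v-v'|$ for $|v|,|v'|\le r_0$.

\begin{prop}\label{compact}
\begin{enumerate}
\item[(a)] The distance $d$, which may take the value $\infty$, defines the topology of $X$. One has $\cL=\Lip(X,d)$, and $L(u)$ is the Lipschitz constant of $u$.
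\item[(b)] If $d(x,y)<r_0$, there is $v$ with $|v|\le d(x,y)$ and $d(\varphi_vx,y)\le Cd(x,y)^2$.
\end{enumerate}
\end{prop}

\proof Let $0<r\le r_0$, and let $O\subset X$ be open and nonempty. Let $\ell(z)$ be the infimum of the lengths of the chains which carry $z$ into $O$. The sets $\{\ell<t\}$ are open, and $\ell(\varphi_vz)\le\ell(z)+|v|$. By Lemma \ref{lip}, $(r-\ell)_+$ agrees a.e.\ with a function $\psi\in\cL$ such that $L(\psi)\le1$. By continuity $\psi=r$ on $O$.

(a) Choose a finite $r/8$-net $(v_i)$ in the ball of radius $r$ in $\R^m$. If $\ell(z)<r$, then by \eqref{chain} some $\varphi_{v_i}z$ is within $r/2$ of $O$, so that $\psi(\varphi_{v_i}z)\ge r/2$. By \eqref{quasi},
\[
\|\nabla\psi\|_2^2\le\lambda\{\ell<r\}\le C_r\,\lambda\{\psi\ge r/2\}\le C'_r\|\psi\|_2^2 ,
\]
with constants independent of $O$. The functions $\psi/\|\psi\|_2$ therefore lie in a compact subset of $L^2$, and their squares are uniformly integrable. Hence $\lambda\{\ell<r\}\ge c(r)>0$ for every $O$.

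Let $L(u)\le1$ and $\|u\|_\infty>2r$. With $O=\{|u|>2r\}$ one has $|u|>r$ on $\{\ell<r\}$, so $\|u\|_2^2\ge r^2c(r)$. Thus convergence in $L^2$ implies uniform convergence on the set $\{u:L(u)\le1,\ \|u\|_\infty\le1\}$. This set is compact in $L^2$, hence in $C(X)$, and so it is equicontinuous. By truncation, $\min(d(x,y),2)$ is the supremum of $|u(x)-u(y)|$ over this set. It is therefore a continuous distance on the compact space $X$, and it defines the topology. The description of $\cL$ now follows from \eqref{P} and Lemma \ref{lip}.

(b) Take $d(x,y)<r\le r_0$ and $O=B(y,\eps)$. Then $\psi(x)\ge r-d(x,y)>0$. Since $\lambda$ has full support, there is $z\in B(x,\eps)$ with $\ell(z)<r$. By \eqref{chain} there is $v$ with $|v|<r$ and $d(\varphi_vz,y)\le\eps+Cr^2$. Let $\eps\to0$ and $r\to d(x,y)$, and take a limit point of these $v$.
\endproof

\section{Local charts}\label{charts}

\begin{lem}\label{tangent}
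There is a Lipschitz map $x\mapsto Q_x$ from $X$ to the orthogonal projections of $\R^m$ such that, uniformly in $x$,
\begin{align}
d(\varphi_vx,x)&\le|Q_xv|+C|v|^2&&(|v|\le r_0),\label{upper}\\
d(\varphi_vx,\varphi_{v'}x)&=|Q_x(v-v')|+o(|v-v'|)&&(v,v'\to0).\label{strict}
\end{align}
For $u\in\cL$ one has $\nabla u(x)\in V_x:=Q_x\R^m$ a.e.
\end{lem}

\proof Put $\mu(x,v)=d(\varphi_vx,x)$. By \eqref{P},
\[
\mu(\varphi_hx,v)\le d(\varphi_h\varphi_vx,\varphi_hx)+C|h||v|\le\mu(x,v)+C'|h||v| .
\]
By Lemma \ref{lip}, $\mu(\cdot,v)$ is Lipschitz with constant $C|v|$. It follows that
\[
\mu(x,(s+t)v)\le\mu(x,sv)+\mu(\varphi_{sv}x,tv)\le\mu(x,sv)+\mu(x,tv)+Cst|v|^2
\]
for $s,t\ge0$ with $(s+t)|v|\le r_0$. So $f(t)=\mu(x,tv)-Ct^2|v|^2/2$ is continuous and subadditive, with $f(0)=0$. Hence $f(t)/t$ tends to its supremum as $t\to0^+$. We obtain
\[
n_x(v):=\lim_{t\to0^+}\mu(x,tv)/t\le|v|,\qquad\mu(x,v)\le n_x(v)+C|v|^2 .
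\]
The functions $(x,v)\mapsto\mu(x,tv)/t$ are uniformly Lipschitz on the compact set $X\times\{|v|\le1\}$. So the convergence is uniform, and $n_x(v)$ is Lipschitz in $x$. By \eqref{P}, $n_x$ is a seminorm, and
\[
d(\varphi_vx,\varphi_{v'}x)=\mu(\varphi_vx,v'-v)+O(|v||v'-v|)=n_x(v'-v)+o(|v'-v|).
\]

Let $Q_x$ be the projection onto $(\ker n_x)^\perp$. It remains to see that $n_x(v)=|Q_xv|$. Clearly $n_x(v)=n_x(Q_xv)\le|Q_xv|$. Proposition \ref{compact}(b), applied to $y=\varphi_{tv}x$, gives $v_t$ with $|v_t|\le\mu(x,tv)$ and $d(\varphi_{v_t}x,\varphi_{tv}x)=O(t^2)$. A limit point $v'$ of $v_t/t$ satisfies $|v'|\le n_x(v)$ and $n_x(v-v')=0$. So $|Q_xv|=|Q_xv'|\le n_x(v)$. The map $Q$ is Lipschitz because $\langle Q_xv,v\rangle=n_x(v)^2$.

Finally, $|U_{tv}u-u|\le L(u)\mu(\cdot,tv)$ gives $|\delta_vu(x)|\le L(u)|Q_xv|$ for almost every $x$ and all $v\in\Q^m$. Hence $\nabla u(x)\in V_x$.
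\endproof

In particular $\dim V_x$ is locally constant.

\begin{prop}\label{chart}
There is $r_1>0$ such that, for every $x$, the map $v\mapsto\varphi_vx$ is a bi-Lipschitz homeomorphism from a neighborhood of $0$ in $V_x$ onto $B(x,r_1)$. Its inverse $F_x$ satisfies
\begin{equation}\label{Fx}
|F_x(\varphi_hz)-F_x(z)-Q_xh|\le C|h|\,(d(x,z)+|h|)
\end{equation}
whenever $z,\varphi_hz\in B(x,r_1)$ and $|h|\le r_1$.
\end{prop}

\proof Choose $r_1\le r_0/4$ so small that the error in \eqref{strict} is at most $|v-v'|/10$ for $|v|,|v'|\le4r_1$. The map is then bi-Lipschitz on the closed ball of radius $4r_1$ in $V_x$.

Let $y\in B(x,r_1)$, and let $v$ minimize $s=d(\varphi_vx,y)$ on this ball. Then $s<r_1$ and $d(\varphi_vx,x)<2r_1$, so $|v|<3r_1$. By Proposition \ref{compact}(b) there is $h$ with $|h|\le s$ and $d(\varphi_h\varphi_vx,y)\le Cs^2$. Thus
\[
d(\varphi_{v+Q_xh}x,y)\le d(\varphi_{v+Q_xh}x,\varphi_{v+h}x)+C|v||h|+Cs^2\le(\tfrac1{10}+C'r_1)\,s .
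\]
If $r_1$ is small enough, minimality forces $s=0$. This proves the first assertion.

Now let $v=F_x(z)$, $h'=Q_xh$ and $z'=\varphi_{h'}z$. By \eqref{P} and \eqref{upper},
\[
d(\varphi_hz,\varphi_{v+h'}x)\le|Q_{z'}(h-h')|+C|h|^2+C|v||h| .
\]
Since $Q_x(h-h')=0$ and $Q$ is Lipschitz, the first term is at most $Cd(x,z')|h|$. The bi-Lipschitz property now gives \eqref{Fx}.
\endproof

Thus $X$ is a closed Lipschitz manifold.

\section{Functions with H\"older gradient}\label{holder}

The charts $F_x$ need not be $C^1$-compatible. We correct them by repeated averaging. Fix $\chi\ge0$ in $C_c^\infty(\R^m)$, supported in the unit ball and of integral one, and put $\chi_\eps(v)=\eps^{-m}\chi(v/\eps)$. For $\eps\le r_0/2$ and $u\in\cL$ define
\[
M_\eps u=\int\chi_\eps(v)\,U_vu\,dv,\qquad K(u,\eps)=\inf_{w\in\cL^m}\big(\|\nabla u-w\|_\infty+\eps L(w)\big).
\]
By Lemma \ref{lip}, $L(M_\eps u)\le e^{C\eps}L(u)$ and $\|M_\eps u-u\|_\infty\le\eps L(u)$.

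\begin{lem}\label{step}
There is a constant $C_1$ such that, for all $0<\tau\le1$,
\begin{align*}
\|\nabla M_\eps u-\nabla u\|_\infty&\le C_1\big(K(u,\eps)+\eps L(u)\big),\\
K(M_\eps u,\tau\eps)&\le C_1\big(\tau K(u,\eps)+\eps L(u)\big).
\end{align*}
\end{lem}

\proof All errors are measured in $L^\infty$. By \eqref{grad}, $\nabla M_\eps u=M_\eps\nabla u+O(\eps L(u))$. Writing $\nabla u=w+(\nabla u-w)$ gives the first estimate.

Put $G_\eps f=-\int(\partial\chi_\eps)(v)\,U_vf\,dv$, where $\partial$ is the gradient on $\R^m$. By Lemma \ref{lip},
\[
U_hM_\eps u=\int\chi_\eps(v-h)\,U_vu\,dv+O(\eps|h|L(u)).
\]
Differentiating along rays at $h=0$ gives $\nabla M_\eps u=G_\eps u+O(\eps L(u))$. The function $G_\eps u$ is Lipschitz, and by \eqref{grad} one has $\delta_jG_\eps u=G_\eps\delta_ju+O(L(u))$. Now $\|G_\eps f\|_\infty\le C\|f\|_\infty/\eps$, and also $\|G_\eps f\|_\infty\le CL(f)$ because $\int\partial\chi_\eps=0$. Hence
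\[
L(G_\eps u)\le CK(u,\eps)/\eps+CL(u).
\]
Taking $w=G_\eps u$ in the definition of $K(M_\eps u,\tau\eps)$ gives the second estimate.
\endproof

\begin{prop}\label{C1a}
Let $0<\alpha<1$ and $x\in X$. The vectors $\nabla u(x)$, where $u\in\cL$ has an $\alpha$-H\"older gradient, span $V_x$.
\end{prop}

\proof These vectors lie in $V_x$ by Lemma \ref{tangent} and continuity. It suffices to approximate a given $q\in V_x$ by them. In this proof the constants may also depend on $\alpha$ and $q$.

Choose $\psi\in C_c^\infty(V_x)$ with $\partial\psi(0)=q$. For small $\rho>0$ put $u_0=\rho\,\psi(F_x/\rho)$ and $w_0=(\partial\psi)(F_x/\rho)$, both extended by zero. Then $L(u_0)\le C$ and $L(w_0)\le C/\rho$. By \eqref{Fx}, $\|\nabla u_0-w_0\|_\infty\le C\rho$. So $K(u_0,\rho^2)\le C\rho$.

Fix $\tau\le1/2$ with $C_1\tau\le\tau^\alpha/2$. Put $\eps_l=\tau^l\rho^2$ and $u_{l+1}=M_{\eps_l}u_l$. The $L(u_l)$ are bounded, since $\sum\eps_l\le 1$. By Lemma \ref{step}, the numbers $K_l=K(u_l,\eps_l)$ satisfy $K_{l+1}\le\frac12\tau^\alpha K_l+C\tau^l\rho^2$. Hence
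\[
K_l\le C\rho\,\tau^{\alpha l},\qquad\|\nabla u_{l+1}-\nabla u_l\|_\infty\le C\rho\,\tau^{\alpha l}.
\]
So the $u_l$ converge, with their gradients, in $L^\infty$ to some $u\in\cL$, and $K(u,\eps_l)\le C\rho\,\tau^{\alpha l}$. Thus $\nabla u$ is a uniform limit of continuous functions, and it varies by at most $C\rho\,\tau^{\alpha l}$ over distances at most $\eps_l$. It is therefore $\alpha$-H\"older. Finally $\|\nabla u-w_0\|_\infty\le C\rho$, so $|\nabla u(x)-q|\le C\rho$.
\endproof

\section{Reconstruction Theorem}\label{recon}

\begin{proof}[Proof of Theorem \ref{main}]
{\em The atlas.} Let $\cC^1$ (resp.\ $\cC^{1,\alpha}$) be the space of real $u\in\cL$ with continuous (resp.\ $\alpha$-H\"older) gradient. For $u\in\cC^1$ one has $u(\varphi_vy)-u(y)=\int_0^1\langle v,\nabla u(\varphi_{tv}y)\rangle dt$ at every point. By Proposition \ref{chart} and \eqref{strict}, uniformly as $d(y,z)\to0$,
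\begin{equation}\label{taylor}
u(z)-u(y)=\langle\nabla u(y),F_y(z)\rangle+o(d(y,z)),\qquad|F_y(z)|=(1+o(1))\,d(y,z).
\end{equation}
Given $x$, choose by Proposition \ref{C1a} functions $u_1,\dots,u_p\in\cC^{1,\alpha}$ whose gradients at $x$ form a basis of $V_x$. For $y$ near $x$, the linear map $A_y:V_y\to\R^p$, $v\mapsto(\langle\nabla u_i(y),v\rangle)_i$, has a uniformly bounded inverse. By \eqref{taylor}, $u=(u_1,\dots,u_p)$ is bi-Lipschitz near $x$. It is open there by invariance of domain.

For $f\in\cC^1$, \eqref{taylor} shows that $f\circ u^{-1}$ is differentiable at $u(y)$, with derivative $\langle\nabla f(y),A_y^{-1}\,\cdot\,\rangle$. This is continuous in $y$, and $\alpha$-H\"older if $f\in\cC^{1,\alpha}$. So the maps $u$ form a $C^{1,\alpha}$ atlas, and the atlases for the various $\alpha$ define the same $C^1$ structure. Conversely a $C^1$ function $f$ is Lipschitz, and differentiation along the flows gives $\delta_jf=\sum_i(\partial f/\partial u_i)\,\delta_ju_i$. Hence $\cC^1=C^1(X,\R)$, and the $\delta_j$ are vector fields of class $C^\alpha$.

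{\em The metric.} The map $v\mapsto\delta_v(y)$ is an isomorphism $V_y\to T_yX$, and it vanishes on $V_y^\perp$. Let $g$ be the metric which makes it an isometry on $V_y$. It is of class $C^\alpha$, and $|df|_g=|\nabla f|$ for $f\in\cC^1$. By \eqref{taylor} a $C^1$ curve has the same length for $d$ and for $g$, so $d\le d_g$. The curve $t\mapsto\varphi_{tv}z$ has speed at most $|v|$ for $g$. By Lemma \ref{lip} the truncations of $d_g(\cdot,y)$ then satisfy $L\le1$, so $d_g\le d$.

{\em The measure.} Consider a component of $X$, of dimension $p$. By compactness and Proposition \ref{chart}, any two of its points $x,y$ are joined by a chain of uniformly bounded length. By \eqref{quasi} and \eqref{P},
\[
\lambda(B(x,s))\le C\lambda(B(y,Cs)).
\]
For small $s$ the component is covered by at most $Cs^{-p}$ balls of radius $s$, and it contains at least $s^{-p}/C$ disjoint ones. So $\lambda(B(x,s))$ is comparable to $s^p$. Therefore $\lambda=\rho\,\nu$ with $\rho^{\pm1}$ bounded, where $\nu$ is the Riemannian measure, that is, the Hausdorff measure of $d$. Since $\varphi_v$ is $e^{C|v|}$-bi-Lipschitz, $\nu$ also satisfies \eqref{quasi}. Hence $\|U_v\log\rho-\log\rho\|_\infty\le C|v|$, and $\rho$ is Lipschitz by Lemma \ref{lip}.

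{\em The operator.} The closure of $C^1(X)$ in $W$ is $H^1(X)$. It contains $\Lip(X)\supset\cA$, so $W=H^1(X)$. Let $S$ be the Lipschitz bundle with fibers $e(x)\C^n$. By Lemma \ref{dom}, $\Dom D=H^1(X,S)$ and $D$ is the differential operator \eqref{Dform}. The identity $[D,f]^2=-|df|_g^2$ is \eqref{cliff}. Multiplication by $\rho^{1/2}$ identifies $\cH$ with $L^2(X,S,\nu)$ and changes $D$ only by a bounded endomorphism.
\end{proof}

By the minimax principle, the $k$-th characteristic value of the resolvent of $D$ is comparable to $k^{-1/p}$, where $p$ is the largest dimension of a component, if $p\ge1$. The dimension axiom is thus a consequence of our conditions.

\begin{proof}[Proof of Corollary \ref{smoothable}]
One direction follows from Theorem \ref{main} and \cite{Wh36}. For the other, take $\cA=C^\infty(X)$, let $D$ be the Hodge--de Rham operator of a smooth metric, and let $\cE$ be the module of smooth forms. Since $D^2$ has scalar principal symbol, (3) follows from \cite[Lemma 13.2]{Co}, as in the proof of \cite[Theorem 11.4]{Co}.
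\end{proof}

We turn to the converse. A form $\omega$ on a Lipschitz manifold is {\em flat} if $\omega$ and $d\omega$ are locally bounded. Flat forms are stable under wedge products and obey the Leibniz and Stokes formulas \cite{Wh57}.

\begin{defn}\label{dirac}
A {\em Dirac structure} on a closed Lipschitz manifold $Y$ is a Lipschitz Hermitian bundle $S$ of positive rank, together with the following data on each chart of an atlas:
\begin{itemize}
\item flat $1$-forms $\theta^1,\dots,\theta^p$, with dual frame $e_1,\dots,e_p$, such that $\theta^1\wedge\dots\wedge\theta^p$ has constant sign and is bounded away from zero;
\item anticommuting skew-adjoint Lipschitz sections $c_a$ of $\End\,S$ with $c_a^2=-1$.
\end{itemize}
We require that $\sigma(u)=\sum c_a\,e_a(u)$ does not depend on the chart. A {\em Dirac operator} is a linear map $D_0:\Lip(Y,S)\to L^\infty(Y,S)$ which is symmetric for $\nu=|\theta^1\wedge\dots\wedge\theta^p|$ and satisfies $[D_0,u]=\sigma(u)$ for $u\in\Lip(Y)$.
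\end{defn}

Dirac operators always exist, because flatness implies that the $e_a$ have bounded divergence.

\begin{proof}[Proof of Theorem \ref{converse}]
Embed $S$ isometrically in a trivial bundle, as the range of a Lipschitz projection, and let $\nabla^S$ be the induced connection. Then $D_0-\sum c_a\nabla^S_{e_a}$ is a bounded endomorphism. We claim that
\begin{equation}\label{bochner}
\langle D_0\xi,D_0\eta\rangle=\langle\nabla^S\xi,\nabla^S\eta\rangle+O(\|\xi\|_{H^1}\|\eta\|+\|\xi\|\,\|\eta\|_{H^1}).
\end{equation}
Use a partition of unity and pass to components. Up to errors of this size, the terms containing $c_ac_b$ with $a\ne b$ combine into integrals
\[
\int f\,(e_au\;e_bu'-e_bu\;e_au')\,d\nu=\pm\int f\,du\wedge du'\wedge\omega=\mp\int u\,d(f\,du'\wedge\omega).
\]
Here $f$ is a fixed Lipschitz function supported in a chart, and $\omega$ is the product of the remaining $\theta^l$. The last integral is $O(\|u\|_2\|du'\|_2)$, which proves \eqref{bochner}. In particular $\Dom\overline{D_0}=H^1(Y,S)$.

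Assume (i). By Rellich's theorem $\overline{D_0}$ has compact resolvent. Conditions (1) and (2) hold with $\cE=\Lip(Y,S)$. Condition (3$'$) follows from \eqref{bochner}, since $[\nabla^S,T]$ is bounded. Here $W=H^1(Y)$ and $\cL=\Lip(Y)$, so $X=Y$ with the same Lipschitz structure. In the $C^1$ structure of Theorem \ref{main}, the fields $e_a=-N^{-1}\sum_j\Tr(c_a\gamma_j)\,\delta_j$ are continuous. This gives (ii).

Assume (ii). In a $C^1$ chart and a Lipschitz unitary trivialization, $D_0$ has continuous principal coefficients and a bounded term of order zero. Near each point it therefore agrees with an operator on $\R^p$ whose principal coefficients are uniformly close to those of a constant Dirac operator. For real $\mu$ with $|\mu|$ large, a Neumann series shows that this operator plus $i\mu$ has an inverse $R:L^2\to H^1$, of norm $O(1/|\mu|)$ on $L^2$. Take a partition of unity $\chi_k$ subordinate to finitely many such neighborhoods, and cutoffs $\chi'_k$ in them with $\chi_k'\chi_k=\chi_k$. Then
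\[
(\overline{D_0}+i\mu)\sum_k\chi'_kR_k\chi_k=1+O(1/|\mu|).
\]
So $\overline{D_0}+i\mu$ is onto for both signs of $\mu$, which gives (i).

Finally consider a triple satisfying (1), (2), (3$'$). Let $\theta$ be the continuous $\R^m$-valued $1$-form on $X$ defined by $\theta_y(\delta_v)=Q_yv$. By \eqref{Fx}, and since $Q$ is Lipschitz, $|\theta-dF_x|\le Cd(x,\cdot)$ a.e.\ on $B(x,r_1)$. Mollify $\theta$ at scale $\eps$ in a chart. As $dF_x$ is closed, the exterior derivative of the mollified form at $x$ can be computed from $\theta-dF_x$. It is therefore bounded uniformly in $x$ and $\eps$, and $\theta$ is flat.

Choose local Lipschitz orthonormal frames $v_a$ of the bundle $(V_x)$. Put $\theta^a=\langle v_a,\theta\rangle$ and $c_a=\sum_j(v_a)_j\gamma_j$. The dual frame is $e_a=\sum_j(v_a)_j\delta_j$, and $\sum c_ae_a(u)=[D,u]$. By \eqref{cliff} this is a Dirac structure on $S$, and $D$ restricts to one of its Dirac operators. It satisfies (i), since Lipschitz sections are dense in $H^1(X,S)$.
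\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
Now $D\cE\subset\cE$. So $\delta_j(\cA)\subset\cA$ and $B\in M_n(\cA)$. Fix $0<\beta<\alpha<1$. Then $\cA\subset C^{1,\alpha}(X)$, the bundle $S$ is of class $C^{1,\alpha}$, and $D$ is an elliptic system with $C^\alpha$ coefficients. We use the $L^q$ and Schauder theory of such systems \cite[Chapter 6]{Mo}. It shows that $R=(D+i)^{-1}$ maps $L^q$ to $W^{1,q}$ for $2\le q<\infty$, and is an isomorphism $C^\beta\to C^{1,\beta}$ and $C^\alpha\to C^{1,\alpha}$. By the Sobolev embeddings, $\Dom D^k$ embeds continuously in $C^{1,\alpha}(X,S)$ for large $k$.

The space $C^{1,\alpha}$ is dense in $C^\alpha$ for the $C^\beta$ norm. By induction on $k$, the subspace $R^kC^\alpha$ of $\Dom D^k$ is therefore dense in $C^{1,\alpha}=RC^\alpha$ for the $C^{1,\beta}$ norm. Since $\cE$ is dense in $\Dom D^k$, it is $C^1$-dense in $C^{1,\alpha}(X,S)$. Approximating the sections $f\eta_l$ and using $f=N^{-1}\sum fe_{ll}$, we see that $\cA$ is $C^1$-dense in $C^{1,\alpha}(X)$.

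So every point has a chart $(u_1,\dots,u_p)$ with $u_i\in\cA$. In it $\partial/\partial u_i=\sum_lg_{il}\,\Gamma(u_l,\cdot)$, where $(g_{il})$ is the inverse of $(\Gamma(u_i,u_l))$. The algebra generated on the chart by $\cA$ and $\det(\Gamma(u_i,u_l))^{-1}$ consists of $C^1$ functions and is stable under the $\partial/\partial u_i$. It therefore consists of $C^\infty$ functions. These charts thus form a smooth atlas with $\cA\subset C^\infty(X)$. In this atlas $S$ and $D$ are smooth, so $C^\infty(X,S)\subset\bigcap\Dom D^k=e\cA^n$. Hence $C^\infty(X)\subset\cA$.
\end{proof}

A triple as in \cite[Theorem 1.1]{Co} satisfies the hypotheses of Theorem \ref{smooth}, with $\lambda$ given by the Dixmier trace. Its antisymmetric cycle defines a nowhere vanishing $p$-form, real up to a constant factor, and the dimension axiom gives $\dim X\le p$. So $X$ is oriented and of pure dimension $p$, and the full statement of that theorem follows.

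\section{Final remarks}\label{final}

\subsection{Regularity of the endomorphisms is needed}

One could try to impose regularity only on $\cA$ and $[D,\cA]$. With Lipschitz finiteness this allows singularities.

\begin{prop}
There is a commutative spectral triple satisfying {\rm(1)} and {\rm(2)} with the following properties. Every endomorphism of $\cE$ preserves $\Dom D$. For $a\in\cA$, all iterated commutators of $a$ and $[D,a]$ with $|D|$ are bounded. The space $X$ is not a topological manifold.
\end{prop}

\proof Let $\rho$ be a smooth positive function on $\T^2\setminus\{0\}$, equal to $|y|/10$ near $0$, with $|d\rho|\le1/10$. Put $\Omega=(\T^2\setminus\{0\})\times\T$, with coordinates $(y,t)$ and Lebesgue measure. Let $c_1,c_2,c_3$ be Clifford generators on $\C^2$. Take
\[
\cA=\C1+C_c^\infty(\Omega),\qquad\cE=\cA^2,\qquad D=c_1\partial_{y_1}+c_2\partial_{y_2}+\rho^{-1}c_3\partial_t .
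\]
We show that $D$ is essentially self-adjoint on $C_c^\infty(\Omega)^2$ by considering its restriction $D_k$ to each Fourier mode in $t$. For $k=0$ this holds because $C_c^\infty(\T^2\setminus\{0\})$ is dense in $H^1(\T^2)$. For $k\ne0$ and $\eta$ of compact support, squaring $D_k$ gives
\begin{equation}\label{hardy}
\|D_k\eta\|^2\ge\|d\eta\|^2+\tfrac9{10}k^2\|\eta/\rho\|^2 .
\end{equation}
Let $\xi\in\Dom D_k^*$ and $\chi_s=\min(1,\rho/s)$. Approximating $\chi_s$ by $(\chi_s-\eps)_+$ shows that $\chi_s\xi$ is in the domain of the closure of $D_k$. Since $|d\chi_s|\le\chi_s/(10\rho)$, \eqref{hardy} gives
\[
\tfrac9{10}\|\chi_s\xi/\rho\|\le\|D_k^*\xi\|+\tfrac1{10}\|\chi_s\xi/\rho\| .
\]
So $\xi/\rho\in L^2$, and then $\chi_s\xi\to\xi$ in the graph norm as $s\to0$. This proves essential self-adjointness.

By \eqref{hardy} the domain of the closure is $\{\xi\in L^2:d_y\xi,\ \rho^{-1}\partial_t\xi\in L^2\}$. It contains $\cE$, is stable under $M_2(\cA)$, and embeds in $H^1(\T^3)^2$. So the resolvent is compact and (1), (2) hold.

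Let $T$ be a smooth endomorphism with compact support in $\Omega$. Since $D^2$ has scalar principal symbol, the $j$-fold commutator of $T$ with $D^2$ is a compactly supported differential operator of order at most $j$. By interior elliptic estimates, its product with $(1+D^2)^{-j/2}$ is bounded. By \cite[Lemma 13.2]{Co}, these bounds for all $j$ imply that all iterated commutators of $T$ with $|D|$ are bounded.

Finally $\cL$ is the algebra of Lipschitz functions for the metric $dy^2+\rho^2dt^2$. So $X$ is the completion of $\Omega$, in which the added point has a neighborhood homeomorphic to the cone over a $2$-torus.
\endproof

In this example the bracket of $\partial_{y_1}$ with $\rho^{-1}\partial_t$ has unbounded length, so the conclusion of Theorem \ref{bracket} fails.

\subsection{Signature operators}

Every closed oriented Lipschitz manifold carries a signature operator \cite{Te}, and by \cite{Su79,Ke} some of these manifolds have no smooth structure. By Corollary \ref{smoothable} such a manifold is not the space $X$ of any triple satisfying (1), (2), (3). The difference between Lipschitz and smooth manifolds is therefore already visible in the first order conditions on $D$.

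\begin{thebibliography}{99}

\bibitem{AT} L.~Ambrosio, D.~Trevisan, {\em Well-posedness of Lagrangian flows and continuity equations in metric measure spaces}, Anal. PDE 7 (2014), 1179--1234.

\bibitem{Ca} B.~\'Ca\'ci\'c, {\em A reconstruction theorem for almost-commutative spectral triples}, arXiv:1101.5908.

\bibitem{Co96} A.~Connes, {\em Gravity coupled with matter and the foundation of non-commutative geometry}, Comm. Math. Phys. 182 (1996), 155--176.

\bibitem{Co} A.~Connes, {\em On the spectral characterization of manifolds}, J. Noncommut. Geom. 7 (2013), 1--82; arXiv:0810.2088.

\bibitem{Gi} N.~Gigli, {\em Nonsmooth differential geometry: an approach tailored for spaces with Ricci curvature bounded from below}, arXiv:1407.0809.

\bibitem{HK} J.~Heinonen, S.~Keith, {\em Flat forms, bi-Lipschitz parametrizations, and smoothability of manifolds}, Publ. Math. IH\'ES 113 (2011), 1--37.

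\bibitem{HS} J.~Heinonen, D.~Sullivan, {\em On the locally branched Euclidean metric gauge}, Duke Math. J. 114 (2002), 15--41.

\bibitem{Ke} M.~Kervaire, {\em A manifold which does not admit any differentiable structure}, Comment. Math. Helv. 34 (1960), 257--270.

\bibitem{LRV} S.~Lord, A.~Rennie, J.~C.~V\'arilly, {\em Riemannian manifolds in noncommutative geometry}, arXiv:1109.2196.

\bibitem{Mo} C.~B.~Morrey, {\em Multiple Integrals in the Calculus of Variations}, Springer, 1966.

\bibitem{RV} A.~Rennie, J.~C.~V\'arilly, {\em Reconstruction of manifolds in noncommutative geometry}, arXiv:math/0610418.

\bibitem{SS} B.~Stovall, B.~Street, {\em Coordinates adapted to vector fields: canonical coordinates}, arXiv:1709.04528.

\bibitem{SY} B.~Street, L.~Yao, {\em Improving the regularity of vector fields}, arXiv:2105.10120.

\bibitem{Su79} D.~Sullivan, {\em Hyperbolic geometry and homeomorphisms}, in Geometric Topology, Academic Press, 1979, 543--555.

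\bibitem{Su95} D.~Sullivan, {\em Exterior $d$, the local degree, and smoothability}, in Prospects in Topology, Ann. of Math. Stud. 138, Princeton, 1995, 328--338.

\bibitem{Su99} D.~Sullivan, {\em On the foundation of geometry, analysis, and the differentiable structure for manifolds}, in Topics in Low-Dimensional Topology, World Scientific, 1999, 89--92.

\bibitem{Te} N.~Teleman, {\em The index of signature operators on Lipschitz manifolds}, Publ. Math. IH\'ES 58 (1983), 39--78.

\bibitem{We} N.~Weaver, {\em Lipschitz algebras and derivations II: exterior differentiation}, J. Funct. Anal. 178 (2000), 64--112.

\bibitem{Wh36} H.~Whitney, {\em Differentiable manifolds}, Ann. of Math. 37 (1936), 645--680.

\bibitem{Wh57} H.~Whitney, {\em Geometric Integration Theory}, Princeton, 1957.

\bibitem{X} {\em Spin Dirac operators and Sullivan's conjecture on the smoothability of Lipschitz manifolds}, preprint, arXiv:2612.24617.

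\end{thebibliography}

\end{document}
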